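\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step #1}}

\begin{document}

\title{Formation of Facets for a Growing Ising Crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Glauber dynamics of the three dimensional Ising model at a fixed large inverse temperature $\beta$ and in a vanishing magnetic field $h$. We prove that a connected crystal of arbitrary shape, whose size is much larger than $1/h$ and at most $\exp(h^{-1/20})$, grows into the smallest lattice oriented box which contains it, and then stalls. It fills the box by the time $e^{C\beta/h}$, stays inside it until the time $e^{c\beta^2/h}$, and has outgrown it by the time $e^{C\beta^2/h}$. Thus growth eliminates every orientation except those of the six facets. The main tool is a comparison principle, by which any rare motion of an auxiliary equilibrium crystal can be used to push the growing one. It requires no information on the fluctuations of tilted interfaces.
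\end{abstract}

\maketitle

\section{Introduction}

Crystals in equilibrium have facets joined by rounded parts, whereas slowly grown crystals are polyhedra. The classical explanation is kinetic, see \cite{BCF}. A tilted piece of the surface carries steps, and it advances as soon as they move. A facet has to wait for the nucleation of a new monolayer. The fast orientations therefore disappear, and the slow ones remain. The purpose of this paper is to derive this mechanism for the three dimensional Ising model at a fixed positive temperature.

In equilibrium the Ising crystal is described by the Wulff construction \cite{B99,CP00,BIV00}. At low temperatures the Wulff shape has facets \cite{BFL82,BMF86,MS95}, and lattice oriented interfaces are rigid \cite{Dob}. Microscopic facets of solid on solid (SOS) surfaces were found in \cite{BSS05}. To understand how an Ising droplet grows, Ioffe and Shlosman \cite{IS} coupled an SOS surface to Bernoulli bulk fields, and proved that it acquires monolayers through a sequence of first order transitions. In their effective model the surface is flat from the outset, and growth means a succession of equilibrium states with more and more particles. Here the model is the Ising model itself, the time is that of the Glauber dynamics, and the initial crystal need not have any flat part.

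Rectangular growth is well understood in a different regime, where $h$ is fixed and $\beta\to\infty$; see \cite{BC96,DS97,CM13}, and \cite{KS95} for a growth model with a small parameter whose asymptotic shape becomes a cube. In that limit a kink is filled almost irreversibly, and the analysis reduces to that of an energy landscape. When $\beta$ is fixed and $h\to0$, the bias at a kink is only of order $h$, and it competes with a surface entropy of order one per site. In this regime the growth of supercritical droplets was established in \cite{S94,SS98,BGW13}, in the course of the study of metastability. In three dimensions these estimates lose factors $\exp(o(h^{-2}))$ or more, so they do not distinguish between orientations. Barriers of order $1/h$ for flat SOS surfaces appear in \cite{CeM96,GLsos}. We do not know of an earlier identification of the shape of a growing three dimensional Ising crystal at a fixed temperature.

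The difficulty is to show that \emph{all} tilted interfaces, including those with arbitrarily small tilt, are much faster than the facets. Even their equilibrium fluctuations are hard to analyze; see \cite{LL26} for recent progress. We avoid such an analysis. An independent equilibrium crystal is placed inside the growing one and is pushed outwards, one spin at a time. Whenever a large part of it sticks out, that part is handed over to the growing crystal. This produces a path in the configuration space of the latter, and the cost of the path is only the cost of moving the auxiliary crystal.

The hand-over is the cluster swapping of Sheffield \cite{Sh05}, a refinement of the disagreement argument of van den Berg \cite{vdB93}; see also \cite{EHL26}. Encoding a path by a second configuration goes back to Jerrum and Sinclair \cite{JS89}, and paths which sweep the disagreement components of two equilibrium samples are used in \cite{GS26}. We also use entropy production as in \cite{HS77}, and monotone densities as in \cite{PW13}.

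Our results stop short of a complete theory of growth. We do not identify the constants in the exponents, and the true filling time is presumably polynomial in $1/h$ and in the size of the crystal. We expect a cubic shape also at the much later times when the facets advance with constant speed, but we do not prove this.

\section{The Model and the Results}

\subsection{The Model}
We use the language of the lattice gas. A configuration is the set $\sigma\subset\Z^3$ of occupied sites (plus spins), and $\partial\sigma$ is the set of nearest neighbor bonds with exactly one end in $\sigma$. The weight of $\sigma$ is
\[
 \exp\{-\beta|\partial\sigma|+h|\sigma|\}.
\]
Let $\Sigma\subset\Pi\subset\Z^3$, with $\Pi\setminus\Sigma$ finite. The Gibbs measure $\mu^h[\Sigma,\Pi]$ is the probability measure with these weights on $\{\sigma:\Sigma\subset\sigma\subset\Pi\}$. If $\Sigma$ is infinite, bonds and sites are counted in a fixed large box. The sites of $\Pi\setminus\Sigma$ are called \emph{free}, and the others \emph{frozen}. At $h=0$ and large $\beta$ there is a crystal phase $\mu_+$ and a vapor phase $\mu_-$. Their densities satisfy $\rho_+=1-\rho_-$, and $\rho_-\to0$ as $\beta\to\infty$.

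The Glauber dynamics $(\sigma_t)$ updates every site at rate one. A site with $i$ occupied neighbors becomes occupied with probability $(1+e^{\beta(6-2i)-h})^{-1}$, and vacant otherwise. If only the free sites are updated, the dynamics is reversible for $\mu^h[\Sigma,\Pi]$. We use freely the fact that both the dynamics and the Gibbs measures are stochastically increasing in $\Sigma$, $\Pi$ and $h$, and that the dynamics is increasing in the initial configuration \cite{Lig}.

\subsection{Heuristics and statement of the main result}
A cubic droplet of side $m$ costs approximately $6\beta m^2-hm^3$, so a crystal tends to grow once its size is much larger than $1/h$. A square monolayer of side $m$ on a facet costs approximately $4\beta m-hm^2$. Hence a facet faces a barrier close to $4\beta^2/h$. On the other hand, the edges of a crystal in the field $h$ are rounded over a width $O(1/h)$, uniformly in $\beta$. An edge can be displaced by one lattice unit by running a defect along it, and the defect costs $\beta$ times this width. For large $\beta$ the resulting barrier $O(\beta/h)$ is much smaller than that of a facet. So the crystal should grow until its six extreme planes stop it.

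By a \emph{box} in $\R^3$ we mean a product of three open intervals, bounded or not. For an open set $A$ let $\square A$ be the smallest box containing $A$.

\begin{bigthm}\label{thm:A}
There exist positive absolute constants $\beta_0$, $c_*$ and $C_*$ such that the following holds for every $\beta\ge\beta_0$. Let $A\subset\R^3$ be non-empty, open and connected, and let $\ell=\ell(h)$ satisfy
\begin{equation}\label{eq:ell}
 h\ell\to\infty,\qquad \ell\le\exp(h^{-1/20}).
\end{equation}
Start the dynamics on $\Z^3$ from $\sigma_0=\ell A\cap\Z^3$, and let $t=t(h)\to\infty$. For $z\in\R^3$ let $\mathcal L_h(z)$ be the law of the translated configuration $\sigma_t-\lfloor\ell z\rfloor$. Then, in the sense of weak convergence as $h\downarrow0$:

\noindent{\bf A1.} If $t\ge e^{C_*\beta/h}$, then $\mathcal L_h(z)\to\mu_+$ for every $z\in\square A$.

\noindent{\bf A2.} If $t\le e^{c_*\beta^2/h}$, then $\mathcal L_h(z)\to\mu_-$ for every $z\notin\overline{\square A}$.

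\noindent{\bf A3.} If $t\ge e^{C_*\beta^2/h}$, then $\mathcal L_h(z)\to\mu_+$ for every $z\in\R^3$.

\noindent In particular, the macroscopic shape of the crystal is $\square A$ throughout the window $C_*\beta\le h\log t\le c_*\beta^2$.
\end{bigthm}

The limit shape is exactly a box, although the temperature is fixed. A ball, or a large Wulff crystal, turns into a cube. Two overlapping cubes, neither of which would move on its own, fill their common bounding box. Finally, if $A$ is a half-space, then $\square A=A$ for the six lattice orientations, and $\square A=\R^3$ for all the others.

\subsection{Structure of the paper}
Section~\ref{sec:macro} contains a geometric characterization of boxes and the equilibrium input. Section~\ref{sec:replicas} introduces the hand-over of clusters and the auxiliary crystal. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proofs}. The construction of the motion of the auxiliary crystal is postponed to Section~\ref{sec:slide}.

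\subsection{Some notation}
The letters $c$ and $C$ denote positive constants which depend neither on $\beta$ nor on $h$. We first take $\beta$ large, and then $h$ small depending on $\beta$ and on any other fixed parameters. We set
\[
 N=\lfloor1/h\rfloor,\quad a=100N,\quad L=\lceil20\beta\rceil N,\quad s=\lceil N^{1/10}\rceil,\quad k=N^{6/5}.
\]
Lattice distances are taken in the sup-norm, and $Q_r(x)$ is the cube of radius $r$ around $x$. Intervals in the definitions of lattice sets are intervals of integers.

Bonds are identified with the closed plaquettes dual to them. The connected components of $\partial\sigma$ are its \emph{contours}. A finite contour $\gamma$ is the boundary of a unique finite set $\Int\gamma$, whose sites it \emph{encloses}. We have $|\Int\gamma|\le|\gamma|^{3/2}$, and at most $C^m$ contours of size $m$ enclose a given site.

A site $x$ is \emph{solid} in $\sigma$ if no path of vacant sites starting at $x$ reaches distance $s$ from $x$. This is an increasing event, determined in $Q_s(x)$.

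\section{The macroscopic problem}\label{sec:macro}

\subsection{Saturated sets}
A vector is \emph{tilted} if at least two of its coordinates are non-zero. Let us say that an open set $\cS\subset\R^3$ is \emph{saturated} if it has the following property. Whenever $\varphi$ is $C^1$ near a point $z$, $\varphi(z)=0$, $\nabla\varphi(z)$ is tilted, and $\{\varphi<0\}\subset\cS$ near $z$, the point $z$ belongs to $\cS$.

\begin{lemma}\label{lem:box}
Every connected component of a saturated set is a box.
\end{lemma}

\begin{proof}
Every point of $\cS$ lies in a maximal box $R\subset\cS$. It is enough to show that the open faces of $R$ are disjoint from $\cS$, since then so is $\partial R$.

Suppose that $R=R'\times(\alpha,\gamma)$ and that $z=(z',\gamma)\in\cS$ with $z'\in R'$. Choose $0<\delta<\gamma-\alpha$ such that the closed cube of radius $\delta$ around $z$ lies in $\cS$. Let $R''\subset R'$ be a compact rectangle with $z'$ in its interior. Take a smooth function $g$ on $R''$ which vanishes on the boundary, is positive inside, and whose only interior critical point is the maximum $g(z')=1$. A product of two unimodal functions will do. For $\lambda>0$ consider the compact set
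\[
 E_\lambda=\{(y',y_3):\ y'\in R'',\ \ \gamma-\delta\le y_3\le\gamma-\delta+2\delta g(y')^\lambda\}.
\]
These sets increase as $\lambda$ decreases. The set of $\lambda$ with $E_\lambda\subset\cS$ is open, and it contains all large $\lambda$. Suppose that its infimum $\lambda_0$ is positive. Then $\cS$ contains the points of $E_{\lambda_0}$ strictly below the upper graph, and the points of the graph over $\partial R''$ and over $z'$. At the other points of the graph the normal is tilted, so they belong to $\cS$ as well. Thus $E_{\lambda_0}\subset\cS$, a contradiction.

Letting $\lambda\downarrow0$ and then $R''\uparrow R'$, we obtain $R'\times(\alpha,\gamma+\delta)\subset\cS$. This contradicts the maximality of $R$.
\end{proof}

\subsection{Surface tension and Wulff facets}
Let $\tau$ be the surface tension at $h=0$, extended to a norm on $\R^3$ \cite{MMR}. Put $\tau_1=\tau(e_1)$, and let $W=\{x:x\cdot n\le\tau(n)\ \forall n\}$ be the Wulff shape. The next lemma says that the facets of $W$ come within a bounded distance of the edges of the circumscribed cube. The argument is that of \cite{vB75,BFL82,BMF86}; we include it because we need all directions of tilt. See \cite{MS95} for a finer result.

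\begin{lemma}\label{lem:tau}
We have $\beta-2\le\tau_1\le\beta$ and
\[
 [-\tau_1,\tau_1]\times[-(\beta-2),\beta-2]^2\subset W\subset[-\tau_1,\tau_1]^3 .
\]
\end{lemma}

\begin{proof}
The second inclusion is immediate, and $\tau_1\le\beta$ follows by flipping the spins in a half-space. The remaining claims follow from
\begin{equation}\label{eq:tau}
 \tau(n)\ge\tau_1|n_1|+(\beta-2)(|n_2|+|n_3|),
\end{equation}
which it suffices to prove for $n_1=1$.

For an integer valued function $\phi$, let $Z(\phi)$ be the zero field partition function in $[-M,M]\times[1,m]^2$ with boundary condition $\{x_1\le\phi(x_2,x_3)\}$. Only bonds with an end in the cylinder are counted. Ratios are taken in the limit $M\to\infty$, so that $Z(i)/Z(0)=1$ for constants $i$. For $\phi=\lfloor-n_2x_2-n_3x_3\rfloor$,
\[
 \tau(n)-\tau_1=-\lim_{m\to\infty}m^{-2}\log\big(Z(\phi)/Z(0)\big).
\]
Put $\phi_i=(\phi\wedge i)\vee(i-1)$. The four functions theorem \cite{AD} gives
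\[
 Z(\phi\wedge i)\,Z(i-1)\le Z(\phi_i)\,Z(\phi\wedge(i-1)).
\]
Hence $Z(\phi)/Z(0)\le\prod_iZ(\phi_i)/Z(i)$, a product with $O(m)$ non-trivial factors.

The boundary conditions $\phi_i$ and $i$ differ only in the layer $\{x_1=i\}$. Take the cylinder symmetric about this layer. Fix the set of sites whose spin agrees with that of their mirror image, and fix the spins off this set. The remaining spins form a zero field ferromagnet, which contains the layer and is attached to the boundary only through it. The ratio of its two partition functions is the FK probability that the two boundary arcs of the layer are not connected. This probability increases when the bonds off the layer are removed. Therefore $Z(\phi_i)/Z(i)$ is at most the corresponding ratio in the planar Ising model. Summing over the open contour bounds the latter by $Ce^{-(\beta-2)d_i}$, where $d_i$ is the $\ell^1$-distance between the ends of the arcs. Since $\sum_id_i=(|n_2|+|n_3|)m^2+O(m)$, we get \eqref{eq:tau}.
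\end{proof}

\subsection{An equilibrium crystal in a cube}
For $\epsilon\in(0,1]$ define
\begin{equation}\label{eq:p}
 \mathsf C=(-L,0]^3,\qquad p=(-\lceil\epsilon N\rceil,-20N,-20N).
\end{equation}
It is important below that $\epsilon$ may be arbitrarily small at fixed $\beta$.

\begin{lemma}\label{lem:cube}
Under $\mu^{h/2}[\emptyset,\mathsf C]$ the site $p$ fails to be solid with probability at most $e^{-2s}$, and it is vacant with probability at most $\rho_-+e^{-2s}$.
\end{lemma}

\begin{proof}
\step{1} (The variational problem). We use the large deviation principle of \cite{CP00}, see also \cite{B99,BIV00}. Under $\mu^0[\emptyset,\mathsf C]$ the measures $N^{-3}\sum_{x\in\sigma}\delta_{x/N}$ satisfy it in the weak topology, with speed $N^2$ and a good rate function. The rate equals $\tau(E)=\int_{\partial^*E}\tau(n)$ on the profiles $\rho_-+(\rho_+-\rho_-)1_E$, where $E$ is a set of finite perimeter in the rescaled cube, and it is infinite otherwise. By Varadhan's lemma, in the field $h/2$ these measures concentrate exponentially in $N^2$ near the minimizers of
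\[
 F(E)=\tau(E)-\lambda|E|,\qquad\lambda=(\rho_+-\rho_-)/2>3/7.
\]

The set $\mathsf W=7W-7\tau_1(1,1,1)$ lies in the rescaled cube. The Wulff inequality gives $F(E)\ge3|W|^{1/3}|E|^{2/3}-\lambda|E|$, with equality for $E=\mathsf W$. The right hand side is concave in $|E|$, vanishes at zero, and is negative at $|\mathsf W|$. Hence $F(E\cap\mathsf W)>F(\mathsf W)$ unless $E\supset\mathsf W$ up to a null set. Since
\[
 F(E\cup\mathsf W)+F(E\cap\mathsf W)\le F(E)+F(\mathsf W),
\]
every minimizer contains $\mathsf W$. By Lemma~\ref{lem:tau}, $\mathsf W\supset[-2,0]\times[-21,-14]^2$. Put $r_0=\lfloor\epsilon N/2\rfloor$. We conclude that, up to a probability exponentially small in $N^2$,
\begin{equation}\label{eq:dense}
 Q_{r_0}(p)\ \text{contains at most}\ 2\rho_-|Q_{r_0}(p)|\ \text{vacant sites}.
\end{equation}

\step{2} (A density estimate). The following is a discrete version of the usual density estimate for minimal surfaces. Suppose that $p$ is not solid. For $s\le r\le r_0$ let $E_r$ be the vacant component of $p$ in $Q_r(p)$, and let $\hat E_r$ be $E_r$ with its holes filled. Then $\partial\hat E_r$ is connected, encloses $p$, and has $m_r\ge s$ bonds. Let $\alpha_r$ be the number of sites of $\hat E_r$ at distance $r$ from $p$. These sites belong to $E_r$, and all but at most $3\alpha_r$ bonds of $\partial\hat E_r$ belong to $\partial\sigma$.

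If $\alpha_r\le m_r/20$, then flipping all spins in $\hat E_r$ lowers $|\partial\sigma|$ by at least $0.7m_r$ and changes $|\sigma|$ by at most $Nm_r$. By the Peierls argument, the probability that this happens for some $r$ is at most $N\sum_{m\ge s}C^me^{-\beta m/2}\le e^{-3s}$.

Otherwise, put $v_r=\sum_{i=s}^r\alpha_i\le|E_r|$. Then $v_r-v_{r-1}=\alpha_r\ge v_r^{2/3}/20$, so that $v_r^{1/3}-v_{r-1}^{1/3}\ge1/60$. Hence $|E_{r_0}|\ge cr_0^3$, which contradicts \eqref{eq:dense} for large $\beta$. This proves the first claim.

For the second, reveal the vacant components in $Q_s(p)$ which meet its outer layer. If $p$ is solid, it is in none of them. The unrevealed region has occupied boundary conditions, so the conditional probability that $p$ is vacant is at most $1-\rho_+$.
\end{proof}

\section{Two replicas}\label{sec:replicas}

\subsection{Clusters and their weights}
Take an independent bond percolation in which each bond is closed with probability $e^{-2\beta}$. Given configurations $\sigma$ and $\eta$, let $\omega$ be the set of open bonds which have both ends in $\sigma\setminus\eta$ or both ends in $\eta\setminus\sigma$. The components of the graph $(\sigma\triangle\eta,\omega)$ are called \emph{clusters}. Each cluster is \emph{owned} by the one of $\sigma,\eta$ which contains it. To \emph{hand over} a set $K\subset\sigma\triangle\eta$ means to replace $\sigma,\eta$ by $\sigma\triangle K,\eta\triangle K$, and to delete the bonds of $\omega$ which leave $K$.

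Let $e_=$ and $e_{\neq}$ be the numbers of lattice bonds in $\sigma\triangle\eta$ whose ends have equal and different owners, respectively. Then
\[
 |\partial\sigma|+|\partial\eta|=|\partial(\sigma\cup\eta)|+|\partial(\sigma\cap\eta)|+2e_{\neq},
\]
while the conditional probability of $\omega$ is $e^{-2\beta e_=}(e^{2\beta}-1)^{|\omega|}$. Suppose that $\sigma$ and $\eta$ are independent samples of Gibbs measures with fields $h$ and $h'$. Then the probability of $(\sigma,\eta,\omega)$ has the form
\begin{equation}\label{eq:swap}
 \Psi(\sigma\cup\eta,\sigma\cap\eta)\,(e^{2\beta}-1)^{|\omega|}\,e^{(h-h')|\sigma|}
\end{equation}
on the triples which respect the frozen sites. (For infinite configurations, condition on everything outside a large box.) In particular, handing over a cluster $K$ of free sites from $\eta$ to $\sigma$ multiplies the probability by $e^{(h-h')|K|}$.

A cluster is \emph{large} if it has more than $k$ sites, and \emph{small} otherwise. Set $j=\lfloor N^{19/20}\rfloor$.

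\begin{lemma}\label{lem:order}
Every set $S$ of at most $6k$ sites can be ordered so that at most $j$ bonds join any initial segment to the rest of $S$.
\end{lemma}

\begin{proof}
Let $g=\lceil k^{1/4}\rceil$. Some translate of the partition of $\Z^3$ into cubes of side $g$ cuts at most $18k/g$ bonds of $S$. List $S$ cube by cube. The number of bonds in question is at most $18k/g+3g^3=O(N^{9/10})$.
\end{proof}

For the rest of this section $\Lambda$ is finite and $\mu=\mu^h[\emptyset,\Lambda]$. Let $B\subset\Lambda$ with $|B|\le N^4$, and let $\pi'$ be any Gibbs measure with field $h/2$. Say that $\zeta$ is \emph{reachable} from $(\sigma,\eta,\omega)$ if $\zeta=\sigma\triangle(K\cup K')$, where
\begin{itemize}
\item $K\cup K'\subset B$ consists of free sites of $\pi'$;
\item $K$ is a union of large clusters owned by $\eta$;
\item $K'$ lies in a union of at most six small clusters, and at most $j$ bonds of $\omega$ leave $K'$.
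\end{itemize}
There is no restriction on the size or on the shape of $K$.

\begin{lemma}\label{lem:reach}
Let $\sigma\sim\mu$ and $\eta\sim\pi'$ be independent. A given $\zeta$ is reachable with probability at most $e^N\mu(\zeta)$. It is reachable with $K\ne\emptyset$ and $K'=\emptyset$ with probability at most $e^{-N^{1/6}}\mu(\zeta)$.
\end{lemma}

\begin{proof}
Hand over $K\cup K'$. By \eqref{eq:swap}, the probability of the old triple is at most $e^{2\beta j+3hk-h|K|/2}$ times that of the new one, whose first entry is $\zeta$. To recover the old triple we need the deleted bonds, one site in each of the at most $j+6$ components of $K'$, and one site in each cluster of $K$. The first two items leave $e^{O(j\log N)}=e^{o(N)}$ choices. The sum of $e^{-h|K|/2}$ over non-empty $K$ is at most
\[
 (1+e^{-hk/2})^{|B|}-1\le e^{-N^{1/6}}.
\]
Both claims follow by summing over the new triples.\end{proof}

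\subsection{Relaxed measures}
Let $\nu=f\mu$ be a probability measure. Call $\zeta\subset\Lambda$ \emph{steep} if $f(\zeta')<(1-N^{-10})f(\zeta)$ for some $\zeta'$ which differs from $\zeta$ at one site. Call $\nu$ \emph{$u$-relaxed} if $\nu(\text{steep})\le e^{-u}$.

\begin{lemma}\label{lem:relax}
Let $\nu_t$ be the law at time $t$ of the dynamics in $\Lambda$ with vacant boundary conditions and any initial law. For every $t>0$ there is $t'\le t$ with
\[
 \nu_{t'}(\text{\rm steep})\le 8\beta e^{7\beta}N^{20}|\Lambda|/t .
\]
\end{lemma}

\begin{proof}
Write $\nu_t=f_t\mu$. The entropy $\mu(f_t\log f_t)$ is non-negative and at most $8\beta|\Lambda|$. It decreases at the rate
\[
 \sum_{\{\zeta,\zeta'\}}\mu(\zeta)\,c(\zeta,\zeta')\big(f_t(\zeta)-f_t(\zeta')\big)\log\frac{f_t(\zeta)}{f_t(\zeta')},
\]
where the flip rates $c(\zeta,\zeta')$ are at least $e^{-7\beta}$. Each steep $\zeta$ contributes at least $e^{-7\beta}N^{-20}\nu_t(\zeta)$ to this sum.
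\end{proof}

A \emph{path} is a sequence of configurations in which consecutive ones differ in at most one site. Let $\bP$ be a probability measure under which $\sigma\sim\mu$, possibly with additional randomness. Write $\bP^f=f(\sigma)\bP$.

\begin{lemma}\label{lem:path}
Let $\nu=f\mu$ be $u$-relaxed. Suppose that on an event $G$ we are given a path of length at most $N^7$ in $\Lambda$, from $\sigma$ to some $\sigma'$, and that
\[
 \bP(G,\ \text{the path visits }\zeta)\le e^{u/2}\mu(\zeta)\quad\text{for all }\zeta.
\]
Then $\bP^f\big(G,\ f(\sigma')<(1-N^{-3})f(\sigma)\big)\le2e^{-u/2}$.
\end{lemma}

\begin{proof}
On this event the path visits a steep configuration. If $\zeta$ is the first one, then $f(\sigma)\le2f(\zeta)$. So the probability is at most $\sum_{\zeta\ \rm steep}2f(\zeta)e^{u/2}\mu(\zeta)$.
\end{proof}

\subsection{The auxiliary crystal}\label{sub:aux}
Let $b\in\{a,L\}$ and $b'=\min(b+1,L)$. Define
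\begin{gather*}
 B=(-a,0]\times(-b,0]\times(-L,0],\qquad \Pi=(-\infty,0]\times(-b',0]\times(-L,0],\\
 \Sigma=\Pi\setminus B,\qquad \pi=\mu^{h/2}[\Sigma,\Pi].
\end{gather*}
For $b=a$ the set $B$ is a bar along an edge of the cube $\mathsf C$. For $b=L$ it is a slab along a face. In both cases all the neighbors of $B$ in $\mathsf C\setminus B$ are occupied. Therefore $\pi$ dominates $\mu^{h/2}[\emptyset,\mathsf C]$ on $B$, and \emph{the conclusions of Lemma~\ref{lem:cube} hold for $\pi$}.

The next proposition says that this crystal can be pushed out of $\Sigma$ at a cost proportional to its width $b$.

\begin{proposition}\label{prop:slide}
There exist random configurations $\eta_0,\dots,\eta_n\subset\Pi$, an event $G$ with $\bP(G^c)\le e^{-N^{1/6}}$, and a family $\mathcal P$ of at most $e^N$ Gibbs measures with field $h/2$, such that:

\noindent 1. $\eta_0\subset\Sigma$, and $\eta_n$ has law $\pi$.

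\noindent 2. On $G$ the sequence $(\eta_i)$ is a path, and $n\le N^5$.

\noindent 3. The frozen occupied sites of each $\pi'\in\mathcal P$ belong to $\Sigma$, and for every $\xi$
\begin{equation}\label{eq:visit}
 \bP(G,\ \text{the path visits }\xi)\le e^{C\beta b}\sum_{\pi'\in\mathcal P}\pi'(\xi).
\end{equation}
\end{proposition}

\section{Proofs}\label{sec:proofs}

\subsection{A local growth rule}
For a site $x$, a unit vector $\mathfrak n$ and $\kappa\in(0,1/2]$, put
\[
 H(x,\mathfrak n)=\{y\in Q_{2L}(x):\ (y-x)\cdot\mathfrak n\le-\kappa N\}.
\]

\begin{proposition}\label{prop:rule}
There is an absolute constant $C_1$ with the following property. Fix $\kappa$. Assume either that $b=L$, or that $b=a$ and two coordinates of $\mathfrak n$ are at least $\kappa$ in absolute value. Let $Q_{2L}(x)\subset\Lambda$, and let $\nu$ be $C_1\beta b$-relaxed. Then, uniformly in $x$, $\mathfrak n$, $\Lambda$ and $\nu$,
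\begin{align}
 \nu\big(\text{all of $H(x,\mathfrak n)$ is solid, $x$ is not solid}\big)&\le e^{-s},\label{eq:rule1}\\
 \nu\big(\text{all of $H(x,\mathfrak n)$ is solid, $x$ is vacant}\big)&\le\rho_-+o(1).\label{eq:rule2}
\end{align}
\end{proposition}

\begin{proof}
\step{1} (Geometry). By lattice symmetries we may assume that $\mathfrak n_1\ge\mathfrak n_2\ge\mathfrak n_3\ge0$, and that $x$ is the site $p$ of \eqref{eq:p} with $\epsilon=\kappa$. Let $\theta=\mathfrak n_2$ if $b=a$, and $\theta=\mathfrak n_1$ if $b=L$. In both cases $\theta\ge\kappa$. Every $y\in\Sigma$ satisfies $y\cdot\mathfrak n\le-100N\theta$, whereas $p\cdot\mathfrak n\ge-42N\theta$. So $H(p,\mathfrak n)$ contains all the sites of $\Sigma$ which are adjacent to $B$. Let $S$ be the event that these sites are solid.

We shall prove that for every decreasing event $E$ determined in $Q_s(p)$,
\begin{equation}\label{eq:comparison}
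 \nu(S\cap E)\le(1-N^{-3})^{-1}\pi(E)+Ce^{-N^{1/6}}.
\end{equation}
Together with Lemma~\ref{lem:cube} this gives \eqref{eq:rule1} and \eqref{eq:rule2}.

Write $\nu=f\mu$ and $u=C_1\beta b$. Under $\bP$ let $\sigma\sim\mu$, the sequence $(\eta_i)$ of Proposition~\ref{prop:slide}, and the percolation be independent. The same percolation is used for all $i$. Under $\bP^f$ they remain independent, and $\sigma\sim\nu$.

\step{2} (No large cluster sticks out). Let $K_i$ be the union of the large clusters of the pair $(\sigma,\eta_i)$ which are owned by $\eta_i$ and meet $B$. A cluster owned by $\eta_i$ is vacant in $\sigma$ and lies in $\Pi$. If it meets both $B$ and $\Sigma$, then on $S$ it contains a solid site, and so it is small. Thus $K_i\subset B$ on $S$. Also $K_0=\emptyset$.

On $S\cap G$ we now join $\sigma\cup K_i$ to $\sigma\cup K_{i+1}$. Suppose that $\eta_{i+1}=\eta_i\cup\{y\}$. Then $K_{i+1}\supset K_i$. The difference is either empty, or it consists of $y$ and at most six small clusters of $(\sigma,\eta_i)$. Add the sites of these clusters in the order of Lemma~\ref{lem:order}, and add $y$ last. If $\eta_{i+1}$ is obtained by removing a site, use the reverse of this procedure.

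Concatenation gives a path from $\sigma$ to $\sigma\cup K_n$, of length at most $N^5(6k+1)\le N^7$. Every configuration on it is reachable from one of the triples $(\sigma,\eta_i,\omega)$, by a set $K\cup K'\subset\eta_i\cap B$. Such a set consists of free sites for every $\pi'\in\mathcal P$ with $\pi'(\eta_i)>0$. By independence, \eqref{eq:visit} and Lemma~\ref{lem:reach},
\[
 \bP(S\cap G,\ \text{the path visits }\zeta)\le e^{C\beta b}\,|\mathcal P|\,e^N\mu(\zeta)\le e^{u/2}\mu(\zeta),
\]
provided that $C_1$ is large. Apply Lemma~\ref{lem:path}, and then the second part of Lemma~\ref{lem:reach} to $\eta_n\sim\pi$. We get
\begin{equation}\label{eq:nolarge}
\begin{split}
 \bP^f(S,\ K_n\ne\emptyset)&\le\bP(G^c)+2e^{-u/2}+2\,\bE\big[f(\sigma\cup K_n);\ \emptyset\ne K_n\subset B\big]\\
 &\le Ce^{-N^{1/6}}.
\end{split}
\end{equation}

\step{3} (Small clusters). Put $\eta=\eta_n$. Go, in a fixed order, through the small clusters of $(\sigma,\eta)$ which lie in $B$ and meet $Q_s(p)$. If a cluster $K$ is owned by $\eta$, hand it over. If it is owned by $\sigma$, hand it over with probability $e^{-h|K|/2}$. By \eqref{eq:swap} each of these moves is a Metropolis step, so it preserves the law of the triple under $\bP$. Let $(\sigma',\eta')$ be the result.

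Flipping the sites of each cluster in the order of Lemma~\ref{lem:order} gives a path from $\sigma$ to $\sigma'$. By Lemma~\ref{lem:reach} it visits $\zeta$ with $\bP$-probability at most $|Q_s(p)|e^N\mu(\zeta)$. By Lemma~\ref{lem:path}, therefore, $f(\sigma')\ge(1-N^{-3})f(\sigma)$ except with $\bP^f$-probability $2e^{-u/2}$.

On $S\cap\{K_n=\emptyset\}$ every cluster owned by $\eta$ which meets $Q_s(p)$ is small. It also lies in $B$: otherwise it would contain a solid site of $\Sigma$, and $\dist(p,\Sigma)>2s$. So it has been handed over, and consequently $\eta'\cap Q_s(p)\subset\sigma$. In particular $\sigma\in E$ implies $\eta'\in E$. Using \eqref{eq:nolarge},
\[
 \nu(S\cap E)\le(1-N^{-3})^{-1}\,\bE[f(\sigma');\ \eta'\in E]+Ce^{-N^{1/6}}.
\]
Under $\bP$ the pair $(\sigma',\eta')$ has law $\mu\otimes\pi$. So the expectation equals $\pi(E)$, which proves \eqref{eq:comparison}.
\end{proof}

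\subsection{Proof of A1 and A3}\label{sub:lower}
Since $t\to\infty$, comparison with the dynamics in a fixed cube, with occupied or vacant boundary conditions, shows that every limit point of $\mathcal L_h(z)$ lies stochastically between $\mu_-$ and $\mu_+$. Two ordered measures with the same one-site marginals coincide. Hence, in all three parts of the theorem, it is enough to bound one-site probabilities.

Take $b=a$ for {\bf A1} and $b=L$ for {\bf A3}. Choose $C_*$ so that $t\ge e^{2C_1\beta b}$ in both cases. Run the dynamics in $\Lambda=[-\ell^2,\ell^2]^3$ with vacant boundary conditions, from the initial law $\nu_0=\mu^h[\emptyset,\ell A\cap\Lambda]$. Its law $\nu_t$ is dominated by that of $\sigma_t$. It dominates the stationary dynamics in $\ell A\cap\Lambda$, and hence, by the semigroup property, $\nu_t$ is stochastically increasing in $t$. Since $|\Lambda|=e^{o(N)}$, Lemma~\ref{lem:relax} provides $t'\le t$ such that $\nu=\nu_{t'}$ is $C_1\beta b$-relaxed. This measure lies between $\nu_0$ and the law of $\sigma_t$.

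Let $\cS$ be the set of points of $\R^3$ which have a neighborhood $O$ such that
\[
 \lim_{h\to0}\nu(\text{all sites of $\ell O$ are solid})=1.
\]
The set $\cS$ is open, and the same limit holds for every compact subset of $\cS$. By \eqref{eq:ell}, $L/\ell\to0$ and $\ell^3e^{-s}\to0$. So Lemma~\ref{lem:cube}, applied to the translates of $\mathsf C$ inside $\ell A$, shows that $A\subset\cS$.

We claim that $\cS$ is saturated. Let $\varphi$ and $z$ be as in the definition. As in the proof of Holmgren's uniqueness theorem, put $\psi(y)=\varphi(y)+|y-z|^2$. Choose $\delta,\kappa>0$ such that on the ball $\{|y-z|\le2\delta\}$ we have $\{\varphi<0\}\subset\cS$ and $\nabla\psi\ne0$, and two coordinates of $\nabla\psi/|\nabla\psi|$ are at least $\kappa$ in absolute value. The compact set
\[
 D=\{y:\ \delta\le|y-z|\le2\delta,\ \psi(y)\le\delta^2/2\}
\]
lies in $\{\varphi<0\}$, so all sites of $\ell D$ are solid with probability tending to one.

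List the sites $x$ with $|x/\ell-z|<\delta$ and $\psi(x/\ell)\le\delta^2/2$ in increasing order of $\psi(x/\ell)$. Let $\mathfrak n$ be the direction of $\nabla\psi(x/\ell)$. Since $L/N$ is fixed and $L/\ell\to0$, every $y\in H(x,\mathfrak n)$ has $\psi(y/\ell)<\psi(x/\ell)$. So $y$ either precedes $x$ in the list or belongs to $\ell D$. Applying \eqref{eq:rule1} to the first site which is not solid, we see that the whole list is solid, except with probability $o(1)+O(\ell^3e^{-s})$. Thus $z\in\cS$.

By Lemma~\ref{lem:box} the component of $\cS$ which contains $A$ is a box, so $\square A\subset\cS$. If $b=L$, the same argument applies to every non-zero gradient. Then no open ball in $\cS$ can touch the complement of $\cS$, and therefore $\cS=\R^3$.

Finally, for $z\in\cS$ and $x$ at bounded distance from $\ell z$, the bound \eqref{eq:rule2} gives $\bP(x\in\sigma_t)\ge\rho_+-o(1)$. This proves {\bf A1} and {\bf A3}. \qed

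\subsection{Stability of facets and proof of A2}
Part {\bf A2} follows from the next proposition, lattice symmetries, and the assumption $h\ell\to\infty$.

\begin{proposition}\label{prop:barrier}
There are absolute constants $c_1,c_*>0$ such that, with $r=\lfloor c_1\beta/h\rfloor$,
\[
 \bP(x\in\sigma_t)\le\rho_-+o(1)
\]
uniformly in $\sigma_0\subset\bH=\{y:y_3\le-r\}$, in sites $x$ with $x_3\ge r$, and in $t\le e^{c_*\beta^2/h}$.
\end{proposition}

We compare $\sigma_t$ with a sample $\eta$ of Dobrushin's measure. This is the zero field Gibbs measure in a wide infinite vertical cylinder, with boundary condition $V_0=\{y:y_3\le0\}$. Its infinite contour is the boundary of a set $V=V(\eta)$, and its finite contours are called \emph{bubbles}. A connected set of occupied sites either lies in $V$ or is enclosed by a bubble. The same holds for vacant sites and $V^c$.

The infinite contour decomposes into groups of walls \cite{Dob}; see also \cite[Sections 2 and 3]{GL22}. The size $m(F)$ of a group is its excess area. Its \emph{shadow} is the set of columns in which one of its walls, taken alone, makes $V$ differ from $V_0$. The size of a bubble is its number of plaquettes, and its shadow is the projection of its interior. We write $\bar y$ and $\bar K$ for projections on $\Z^2$. The following facts hold for large $\beta$.

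\begin{itemize}
\item[(D1)] Distinct groups and bubbles $F_1,\dots,F_i$ are all present with probability at most $\exp\{-\frac\beta2\sum m(F_l)\}$.
\item[(D2)] The shadow of $F$ has diameter at most $Cm(F)$. At most $C^m$ groups of size $m$ have a given column in their shadow.
\item[(D3)] The number of sites of $V\triangle V_0$ in a set of columns is at most $\sum m(F)^2$, summed over the groups whose shadows meet this set. If $y\in V\triangle V_0$, then $|y_3|\le\sum m(F)$, summed over the groups whose shadows contain $\bar y$.
\end{itemize}

For groups, (D1) and (D2) are Dobrushin's energy and entropy estimates. Bubbles are included in (D1) by the Peierls argument, conditionally on $V$. For (D3), recall that $V$ is obtained by stacking its walls, and that a wall with $m$ vertical plaquettes has height at most $m$ and volume at most $m^2$.

By a \emph{defect} we mean a group of walls, or a bubble which encloses a site with $y_3\in\{0,1\}$. The count in (D2) remains true for defects. By (D1) and (D2), the total size $X$ of the groups whose shadows contain a given column satisfies $\bE e^{\beta X/4}\le2$. Hence
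\begin{equation}\label{eq:height}
 \bP(y\in V\triangle V_0)\le2e^{-\beta|y_3|/4}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
\step{1} (Reductions). By monotonicity we may start from $\bH$ and freeze $\bH$. Let $R=\lceil100e^{c_*\beta^2/h}\rceil$. A chain of updates travels distance $R$ to $x$ by time $t$ with probability at most $(6t)^R/R!\to0$. So we may assume that only the sites of $\Lambda=Q_R(x)\setminus\bH$ are updated. The initial configuration is the minimal one, so its density with respect to $\mu^h[\bH,\bH\cup\Lambda]$ is decreasing. By reversibility and monotonicity, the density of the law of $\sigma_t$ is decreasing for all $t$.

Sample $\eta$, in a cylinder containing $Q_{2R}(x)$, and the percolation. They are independent of each other and of the dynamics, and are kept fixed in time. Fix a time and a site $y\in\Lambda$. Suppose that the cluster $K$ of $y$ is owned by $\sigma_t$ and lies in $\Lambda$. Handing it over is an injective map which lowers $\sigma_t$. By \eqref{eq:swap} and the monotonicity of the density,
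\begin{equation}\label{eq:down}
 \bP(\text{old triple})\le e^{h|K|}\,\bP(\text{new triple}).
\end{equation}

Call a cluster $K$ owned by $\sigma_t$ \emph{big} if $|K|\ge r^2$ or $\diam\bar K\ge r$. Call it \emph{critical} if it is not big, but $|K|\ge r^2/7$ or $\diam\bar K\ge r/3$.

\step{2} (Critical clusters are rare). We claim that, for an absolute constant $c_2\in(0,1/8)$,
\begin{equation}\label{eq:crit}
 \bP(y\text{ belongs to a critical cluster }K\subset\Lambda)\le e^{hr^2-c_2\beta r}.
\end{equation}
Put $\eta'=\eta\cup K$. By \eqref{eq:down}, any bound for Dobrushin's measure applies to $\eta'$ at the cost of a factor $e^{hr^2}$. The part of $K$ in $V_0$ is vacant in $\eta$, and the part outside $V_0$ is occupied in $\eta'$.

One possibility is that a single bubble of $\eta$ or of $\eta'$ encloses all of $K$. Such a bubble has size at least $r/3$, so this case satisfies \eqref{eq:crit}. Otherwise every site of $K$ lies in $V_0\setminus V(\eta)$, or in $V(\eta')\setminus V_0$, or in a bubble of $\eta$ or $\eta'$ which is a defect. There are now two cases.

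Suppose that $\diam\bar K\ge r/3$. The connected set $\bar K$ is covered by shadows. So there is a sequence of distinct defects, each labeled by $\eta$ or $\eta'$, with total size $M\ge cr$, such that the first shadow contains $\bar y$ and consecutive shadows are within distance one. By (D2) there are at most $C^M$ such labeled sequences. One of the labels carries at least half of the total size. By (D1) the probability is at most $e^{hr^2}\sum_{M\ge cr}C^Me^{-\beta M/4}$.

Suppose that $|K|\ge r^2/7$. By (D3), in $\eta$ or in $\eta'$ we have $\sum m(F)^2\ge r^2/14$, summed over the defects whose shadows come within distance $r$ of $\bar y$. Under Dobrushin's measure one of these defects has size at least $r$ with probability at most $Cr^2e^{-\beta r/4}$. Let $Y$ be the sum over the smaller ones, and put $\lambda=\beta/(8r)$. Expand $\prod_F\big(1+(e^{\lambda m(F)^2}-1)1_{\{F\text{ is present}\}}\big)$ and use (D1). This gives
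\[
 \log\bE e^{\lambda Y}\le Cr^2\sum_{m<r}C^me^{-\beta m/2}\lambda m^2e^{\beta m/8}\le\lambda r^2/28 .
\]
Hence $\bP(Y\ge r^2/14)\le e^{-\lambda r^2/28}$, and \eqref{eq:crit} follows.

\step{3} (No big cluster appears). Take $c_1=c_2/2$, so that $hr^2\le c_2\beta r/2$. Let $G_0$ be the event that every site of $\bH$ adjacent to $\Lambda$ belongs to $V(\eta)$ and is enclosed by no bubble of size $r/10$ or more. By \eqref{eq:height} and (D1), $\bP(G_0^c)\le|\Lambda|e^{-c\beta r}$. On $G_0$, a cluster owned by $\sigma_t$ which contains such a site has diameter less than $r/10$ and at most $r^{3/2}$ sites.

One update merges at most six clusters with a new site. So on $G_0$, just before a big cluster meeting $\Lambda$ first appears, there is a critical cluster inside $\Lambda$. By \eqref{eq:crit}, the expected number of updates before time $t$ at which this is the case is at most $t|\Lambda|^2e^{-c_2\beta r/2}$. For small $c_*$ this quantity and $\bP(G_0^c)$ tend to zero.

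\step{4} (The density at $x$). By Step 3, up to an event of vanishing probability, if $x\in\sigma_t\setminus\eta$ then the cluster of $x$ lies in $\Lambda$ and has fewer than $r^2$ sites. Let $O_x$ be the occupied component of $x$ in $\eta$. By \eqref{eq:down},
\[
 \bP(x\in\sigma_t\setminus\eta)\le\bP(x\in\eta\setminus\sigma_t)+\bE\big[e^{h\min(|O_x|,r^2)}-1\big]+o(1).
\]
The event $\{x\in V\}$ contributes at most $2e^{hr^2-\beta r/4}\to0$ to the expectation. Otherwise $O_x$ is empty or is enclosed by a bubble of some size $m$, and $h\min(m^{3/2},r^2)\le mhr^{2/3}$. Since $hr^{2/3}\to0$, (D1) shows that the expectation tends to zero. Thus $\bP(x\in\sigma_t)\le\bP(x\in\eta)+o(1)$.

The same two bounds show that $O_x$ reaches distance $r$ from $x$ with probability $o(1)$. The exploration argument at the end of the proof of Lemma~\ref{lem:cube} then gives $\bP(x\in\eta)\le\rho_-+o(1)$.
\end{proof}

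\section{Sliding the auxiliary crystal}\label{sec:slide}

It remains to prove Proposition~\ref{prop:slide}. Let $T$ be the translation by $e_1$. Note that $\Sigma\subset T\Sigma$, $\Pi\subset T\Pi$ and $T^{-a}\Pi\subset\Sigma$. We construct a path from a sample of $\pi$ to a sample of $T\pi$, and concatenate $a$ translates of it at the end.

The idea is to translate the surface of the crystal inside a growing region $U$, while resampling the bulk fluctuations. A cost is then paid only where $\partial U$ crosses the surface.

\subsection{Bodies and decorations}
For $X,U\subset\Z^3$ define the hybrid
\[
 X_U=(TX\cap U)\cup(X\setminus U).
\]
Let $\pi_U=\mu^{h/2}[\Sigma_U,\Pi_U]$, with partition function $Z_U$. Thus $\pi_\emptyset=\pi$ and $\pi_{\Z^3}=T\pi$. Take a configuration allowed for $\pi_U$ and one allowed for $\pi_{U^c}$. Their union is allowed for $T\pi$, and their intersection for $\pi$. So the four functions theorem gives
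\begin{equation}\label{eq:AD}
 Z_UZ_{U^c}\le Z_\emptyset Z_{\Z^3}.
\end{equation}

A \emph{body} is a set $V$ with $\Sigma\subset V\subset\Pi$ whose boundary is a single contour. A \emph{decoration} of $V_U$ is a family of finite contours which are disjoint from each other and from $\partial V_U$, and whose interiors lie in $\Pi_U\setminus\Sigma_U$. Flipping the spins of $V_U$ in these interiors, one after another, produces a configuration. Let $\Omega_U(V)$ be the set of configurations obtained in this way, and put
\[
 q_U(V)=\pi_U(\Omega_U(V)).
\]

A sample of $\pi$ has exactly one infinite contour. Its finite contours enclose no frozen site, because $\Sigma$ and $\Pi^c$ are infinite and connected. So the sets $\Omega_\emptyset(V)$ form a partition, and $q(V):=q_\emptyset(V)=q_{\Z^3}(V)$ is a probability distribution on bodies.

Consider the random decoration under $\pi_U(\,\cdot\mid\Omega_U(V))$. A line parallel to $e_1$ contains at most $a+1$ free sites, so $|\Int\gamma|\le(a+1)|\gamma|$ for each of its contours. Hence, given all the other contours, $\gamma$ is present with probability at most
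\[
 e^{-\beta|\gamma|+h|\Int\gamma|/2}\le e^{-\beta|\gamma|/2}.
\]
Consequently the union of two independent decorations is dominated by a family in which the contours are present independently, with probabilities $2e^{-\beta|\gamma|/2}$.

The \emph{frame} of $\gamma$ is the smallest lattice box containing $\Int\gamma$, enlarged by one in every direction. A \emph{chain} is a sequence of distinct contours whose consecutive frames intersect. Chains divide a family of contours into \emph{classes}. Frames have diameter at most $|\gamma|$, and at most $C^m$ chains of total size $m$ start with a frame containing a given site $x$. Therefore, in the dominating family,
\begin{equation}\label{eq:chain}
 \bP(\text{the frames of a chain contain $x$ and reach distance $d$ from it})\le\tfrac12e^{-d}
\end{equation}
for all $d\ge0$.

We shall use the following \emph{locality} twice. Whether a contour may occur in a decoration depends only on $\Sigma_U$, $V_U$ and $\Pi_U$ within its frame. The weight of a decorated configuration, divided by that of $V_U$, is a product over any partition of the decoration into subfamilies with disjoint frames. Each factor depends only on $V_U$ within the corresponding frames.

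\subsection{The cost of a hybrid}
Let $\Gamma=\Gamma(V)$ be the set of ends of bonds of $\partial V\cup\partial\Sigma\cup\partial\Pi$ within distance $3$ of $B$. It contains
\[
 \Delta=(V\triangle TV)\cup(\Sigma\triangle T\Sigma)\cup(\Pi\triangle T\Pi).
\]
Let $d_U(x)$ be the distance from $x$ to whichever of $U$, $U^c$ does not contain $x$. Define the \emph{mismatch}
\[
 M(V,U)=M(V,U^c)=\sum_{x\in\Gamma}e^{-d_U(x)}.
\]

\begin{lemma}\label{lem:hybrid}
There is an absolute constant $C_2\ge1$ such that, for all $U$ and $M\ge1$:

\noindent 1. If $M(V,U)\le M$, then $q_U(V)\,q_{U^c}(V)\ge e^{-C_2\beta M}q(V)^2$.

\noindent 2. For every $\eta$, at most $e^{C_2M}$ bodies $V$ satisfy $M(V,U)\le M$ and $\eta\in\Omega_U(V)$.
\end{lemma}

\begin{proof}
1. We have $|V_U|+|V_{U^c}|=|V|+|TV|$. A bond contributes equally to $|\partial V_U|+|\partial V_{U^c}|$ and to $|\partial V|+|\partial TV|$, unless it belongs to $\partial U$ and has an end in $\Delta$. So the product of the weights of $V_U$ and $V_{U^c}$ is at least $e^{-C\beta M}$ times that of $V$ and $TV$.

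Take independent decorations of $V$ and of $TV$. Consider the event that every class of their union whose frames meet $\Delta\cap U$ has all its frames in $U$. By \eqref{eq:chain} and the Harris inequality for the dominating family, its probability is at least
\[
 \prod_{x\in\Delta}\big(1-\tfrac12e^{-d_U(x)}\big)\ge e^{-M}.
\]
On this event exchange the contours of these classes between the two decorations. By locality we obtain decorations of $V_U$ and of $V_{U^c}$, with the same product of relative weights. The map is injective, since it preserves the union of the two families. The claim now follows from \eqref{eq:AD}.

2. The plaquettes of $\partial V$ dual to bonds with no end in $B$ are known. Since $\partial V$ is connected, we can explore the rest of it by finding, for one discovered plaquette after another, the plaquettes of $\partial V$ which touch it. If anything is left to be found at a discovered plaquette, an end $x$ of its bond belongs to $\Gamma$.

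If $d_U(x)>5$, then in $Q_5(x)$ the set $V_U$ coincides with $TV$ or with $V$, according to whether $x\in U$ or not. Since the decoration does not touch $\partial V_U$, the answer can be read off $\eta$. The case $d_U(x)\le5$ occurs at most $6e^5M$ times, each time with a bounded number of possible answers.
\end{proof}

\subsection{The order of the sweep}
A fixed sweep by planes would not do, because a plane may contain a facet of $V$. We choose the sweep depending on $V$, by nested dissection.

First we claim that, except with $q$-probability $e^{-N^{1/5}}$,
\begin{equation}\label{eq:area}
 |\Gamma\cap Q|\le Cr^2\quad\text{for every cube $Q$ of side } r\ge N^{1/5}.
\end{equation}
The boundaries of $\Sigma$, $\Pi$ and of the box $Q'=Q\cap B$ contribute $O(r^2)$. Let $m$ be the number of bonds of $\partial V$ with both ends in $Q'$. In a sample of $\pi$ with body $V$, flip all the spins in $V\cap Q'$. This erases these $m$ bonds, affects at most $6r^2$ others, and changes the number of particles by at most $ar^2$. The erased plaquettes and $\partial Q'$ form a connected set. So there are at most $C^{m+r^2}$ choices for them, and each choice determines $V\cap Q'$ up to complement. Therefore
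\[
 q(m\ge20r^2)\le\sum_{m\ge20r^2}C^{m+r^2}e^{-\beta m+7\beta r^2}\le e^{-r^2},
\]
and \eqref{eq:area} follows by a union bound.

Let $\hat B$ be the box $B$ enlarged by $b$ in every direction. Let $\mathcal U$ be the family of all unions of at most $\log^2N$ sub-boxes of $\hat B$. Then $|\mathcal U|=e^{o(N)}$.

\begin{lemma}\label{lem:sweep}
There is an absolute constant $C_3\ge1$ such that, if $V$ satisfies \eqref{eq:area}, there are sets $\emptyset=U_0\subset U_1\subset\dots\subset U_m=\hat B$ in $\mathcal U$ for which $M(V,U_i)\le C_3b$ and each $U_{i+1}\setminus U_i$ is a box with sides less than $N^{1/5}$.
\end{lemma}

\begin{proof}
The cost of a planar rectangle $F$ is $\sum_{x\in\Gamma}e^{-\dist(x,F)}$. Let $Q$ be a box with sides at most $r$, where $r\ge N^{1/5}$. By \eqref{eq:area}, the total cost of its cross-sections in one direction is at most
\[
 C\sum_{x\in\Gamma}e^{-\dist(x,Q)/2}\le Cr^2.
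\]
So among any $r/4$ of these cross-sections there is one of cost at most $Cr$.

Cut $\hat B$ by cross-sections orthogonal to $e_3$, each of cost at most $Cb$, into boxes with sides at most $3b$. Then split the boxes recursively. A box whose longest side is $r\ge N^{1/5}$ is cut in the middle third of that side, at cost at most $Cr$. Three successive splittings reduce the longest side to at most $3r/4$.

List the initial boxes along $e_3$, and the final cells within each of them in depth-first order. Let $U_i$ be the union of the first $i$ cells. It is a union of $O(\log N)$ boxes. Its boundary lies in $\partial\hat B$, two of the initial cross-sections, and one cut from each generation. The cost of $\partial\hat B$ is negligible, since $\dist(\Gamma,\partial\hat B)\ge b-3$. The remaining costs are bounded by a geometric series with sum $O(b)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:slide}}
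Put $M=C_3b$. By the second part of Lemma~\ref{lem:hybrid}, the sum of $q_{U^c}(V)$ over the bodies with $M(V,U)\le M$ is at most $e^{C_2M}$. Call $V$ \emph{regular} if it satisfies \eqref{eq:area}, and if
\[
 q_{U^c}(V)\le e^{2C_2M}q(V)\quad\text{for all $U\in\mathcal U$ with }M(V,U)\le M .
\]
By Markov's inequality, $V$ is irregular with probability at most $e^{-N^{1/5}}+|\mathcal U|e^{-C_2M}$.

For regular $V$ and $U$ as above, the first part of Lemma~\ref{lem:hybrid} gives $q(V)\le e^{C\beta b}q_U(V)$. Using the second part again, we obtain, for all $U\in\mathcal U$ and all $\eta$,
\begin{equation}\label{eq:density}
 \sum_{\substack{V\ \rm regular\\ M(V,U)\le M}}q(V)\,\pi_U(\eta\mid\Omega_U(V))\le e^{C\beta b}\,\pi_U(\eta).
\end{equation}

Sample a configuration from $\pi$, and let $V$ be its body. If $V$ is irregular, declare a failure and pass directly to the translate of the configuration by $e_1$. Otherwise take the sets $U_i$ of Lemma~\ref{lem:sweep}. We construct successively configurations $\xi_i$ with laws $\pi_{U_i}(\,\cdot\mid\Omega_{U_i}(V))$, starting from the sampled one. Since $\Delta\subset\hat B$, the last configuration has unconditional law $T\pi$.

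To couple $\xi_i$ with $\xi_{i+1}$, take independent decorations of $V_{U_i}$ and $V_{U_{i+1}}$. Exchange the contours of all those classes of their union whose frames do not meet the cell $U_{i+1}\setminus U_i$. By locality this is a measure preserving involution. Use the first decoration before the exchange for $\xi_i$, and the second one after the exchange for $\xi_{i+1}$. Let $Q_i$ be the cell enlarged by $N^{1/5}$. By \eqref{eq:chain}, $\xi_i$ and $\xi_{i+1}$ agree outside $Q_i$, except with probability $Ne^{-N^{1/5}}$. If they do not, declare a failure. If they do, pass from one to the other by changing one site at a time.

For $U\in\mathcal U$ and a box $Q$ with $O(N^{3/5})$ sites, let
\[
 \pi_{U,Q}=\mu^{h/2}[\Sigma_U\setminus Q,\ \Pi_U\cup Q].
\]
Changing the spins in $Q$ changes a weight by a factor of at most $e^{7\beta|Q|}$. Therefore
\[
 \pi_U(\eta=\xi\text{ outside }Q)\le e^{C\beta|Q|}\,\pi_{U,Q}(\xi).
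\]
Combine this with \eqref{eq:density}. The probability that there is no failure and that the path visits $\xi$ is at most
\[
 e^{C\beta b}\sum_{U,Q}\pi_{U,Q}(\xi),
\]
where the sum is over the $e^{o(N)}$ possible values of $(U_i,Q_i)$. All the configurations on the path lie in $T\Pi$, and the frozen occupied sites of each $\pi_{U,Q}$ lie in $T\Sigma$.

Finally, translate this construction by $T^{-a},T^{-a+1},\dots,T^{-1}$. The final law of each translate is the initial law of the next one, so we can concatenate them. The resulting sequence starts in $T^{-a}\Pi\subset\Sigma$, stays in $\Pi$, and ends with law $\pi$. Let $G$ be the event that no failure occurs, and let $\mathcal P$ consist of the translated measures $\pi_{U,Q}$. Then $\bP(G^c)\le e^{-N^{1/6}}$, and on $G$ the length of the path is at most $Ca|\hat B|N^{3/5}\le N^5$. Summing the last bound over the $a$ translates gives \eqref{eq:visit}. This completes the proof of Proposition~\ref{prop:slide}, and with it the proof of Theorem~\ref{thm:A}. \qed

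\end{document}
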